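# The polynomially convex embedding dimension of compact $m$-manifolds is $m+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic smooth map of a compact $m$-manifold into $\mathbb C^{m+1}$ is an embedding with polynomially convex image, and that every continuous function on the image is a uniform limit of holomorphic polynomials. The dimension $m+1$ is optimal. This solves a problem of Izzo and Stout, whose answer was previously known only for $m\le 11$. We give two independent proofs. The first produces real-analytic embeddings and applies to singular real algebraic sets. The second works in any Stein manifold, relative to a holomorphically convex compact set, and for all members of a generic family with any number of parameters.

## 1. Introduction

For a compact set $K\subset\mathbb C^n$, let $P(K)$ be the closure of the holomorphic polynomials in $C(K)$, and let
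$$\widehat K=\{z:\ |Q(z)|\le \|Q\|_K\ \text{ for all polynomials } Q\}.$$
The set $K$ is *polynomially convex* if $\widehat K=K$. If $P(K)=C(K)$, then every compact subset of $K$ is polynomially convex, and hence rationally convex.

General convexity and approximation theorems for real submanifolds usually assume total reality. Duval and Sibony [DS] characterized the rationally convex totally real manifolds. Boudreaux and Shafikov [BS] extended this to regular totally real sets and deduced rational approximation on them. However, when $n<\lfloor 3m/2\rfloor$, some $m$-manifolds have complex tangencies in every embedding into $\mathbb C^n$ [HJL]. The following problem asks whether these unavoidable tangencies obstruct convexity.

**Problem** (Izzo–Stout [IS, Question 4]). What is the least $N(m)$ such that every compact smooth $m$-manifold embeds smoothly in $\mathbb C^{N(m)}$ as a polynomially convex set?

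Gupta and Shafikov [GS1] asked the companion question: how many smooth functions are needed to generate $C(M)$ as a uniform algebra?

### Previous results

No closed $m$-manifold in $\mathbb C^m$ is polynomially convex [St, Corollary 2.3.5], so both numbers are at least $m+1$. Vodovoz and Zaidenberg [VZ] attained $m+1$ with continuous generators and topological embeddings. In the smooth category the following was known.

- Forstnerič–Rosay [FR], Forstnerič [F], Løw–Wold [LW] and Arosio–Wold [AW] proved that *totally real* submanifolds of $\mathbb C^n$ of dimension less than $n$ become polynomially convex after a small perturbation. This gives $N(m)\le\lfloor 3m/2\rfloor$ for $m\geq2$.
- Gupta and Shafikov lowered this bound by one for even $m\ge4$ [GS2] and for orientable manifolds of odd dimension $m\ge5$ [GS3]. Later they obtained $\lfloor 5m/4\rfloor$ for $m\ge4$ [GS4].
- The best previous result is due to Arosio, Samuelsson Kalm and Wold [ASW]. They proved $N(m)=m+1$ for $m\le11$ and $N(m)\le\lfloor5m/4\rfloor-1$ for $m\ge12$, with the same bounds for smooth generators. They state as an open question whether $m+1$ smooth generators always suffice.

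### New results

Smooth means $C^\infty$, and $m\ge1$ throughout. A property is *generic* if it holds on a set containing a dense $G_\delta$.

**Theorem A.** *Let $M$ be a compact smooth $m$-manifold, with or without boundary, and let $n>m$. A generic $f\in C^\infty(M,\mathbb C^n)$ is an embedding such that $f(M)$ is polynomially convex and $P(f(M))=C(f(M))$. If $M$ is closed and real-analytic, the real-analytic embeddings with these properties are dense in $C^\infty(M,\mathbb C^n)$.*

*In particular, $N(m)=m+1$ for every $m$, and the least number of smooth generators of $C(M)$ is exactly $m+1$ for every closed $m$-manifold $M$.*

Uniform approximation cannot be improved to $C^1$ approximation here, since the latter forces $f(M)$ to be totally real [GS1].

Theorem A follows from an algebraic statement that allows arbitrary singularities. Let $\mathcal P_d$ be the space of polynomial maps $\mathbb C^N\to\mathbb C^n$ of degree at most $d$.

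**Theorem B.** *Let $X\subset\mathbb C^N$ be a complex algebraic set of dimension at most $m$. Let $n>m$ and $d\ge m+1$. For every $f\in\mathcal P_d$ outside a proper real algebraic subset, the polynomials in $f_1,\dots,f_n$ are dense in $C(K)$ for every compact $K\subset X\cap\mathbb R^N$.*

Thus $C(K)$ is generated by $m+1$ polynomials for every compact semialgebraic set $K$ of dimension $m$. This includes all $m$-dimensional polyhedra.

The next theorem shows that failure of convexity is avoided even in generic families of arbitrarily large dimension. We write $F_t=F(t,\cdot)$.

**Theorem C.** *Let $Z$ be a Stein manifold of dimension $n$, and let $L\subset Z$ be compact and $\mathcal O(Z)$-convex. Let $M$ and $T$ be smooth manifolds without boundary, with $\dim M=m<n$ and $\dim T=q\geq0$ arbitrary. Let $A\subset M$ be closed, and let $F^0:T\times M\to Z$ be smooth with $F^0(T\times A)\subset L$. Give*
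$$\mathcal F=\{F\in C^\infty(T\times M,Z):\ F=F^0\text{ on }T\times A\}$$
*the topology of smooth convergence on compact sets.*

*For a generic $F\in\mathcal F$, the following holds for every $t\in T$ and every compact $B\subset M$. The set $K=L\cup F_t(B)$ is $\mathcal O(Z)$-convex, and every $u\in C(K)$ that is uniformly approximable by $\mathcal O(Z)$ on $L$ is uniformly approximable by $\mathcal O(Z)$ on $K$.*

The sets $L$ and $A$ may be empty. Already for $Z=\mathbb C^n$ and $q=0$, this removes the hypothesis of total reality from the perturbation theorem [AW, Theorem 1.4].

**Corollary D.** *Let $M$ be a closed smooth manifold and $Z$ a Stein manifold with $\dim_{\mathbb R}M<\dim_{\mathbb C}Z$. The inclusion of the space of smooth embeddings $M\to Z$ with $\mathcal O(Z)$-convex image into the space of all smooth embeddings is a weak homotopy equivalence.*

**Corollary E.** *Every compact smooth manifold of dimension $m\ge2$ embeds smoothly in $\mathbb C^{m+1}$ as a set $K$ such that $\widehat K\setminus K$ is nonempty and contains no analytic disc.*

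Corollary E concerns another question in [IS], for which [GS4] gives the bound $\lfloor5m/4\rfloor$.

For *rational* generation, Theorem A and [GS1] show that the optimal number of smooth generators is $m$ or $m+1$. We do not decide between these two values.

### Methods and credit

Earlier work analyses the CR singularities stratum by stratum. Neither of our proofs needs a description of them.

For Theorem B, we show that a nonzero measure orthogonal to the polynomials in $f$ produces an infinite chain of points in $X$, linked alternately by the fibres of $f$ and of its conjugate map. A dimension count excludes such chains. Studying the supports of annihilating measures is a classical technique. The two families of fibres are a global analogue of the pair of involutions of Moser and Webster [MW].

For Theorem C, we use an idea from [LW, AW]: put small pieces of the manifold into complex hypersurfaces in general position. In those papers the pieces are disjoint, and the grid between them is handled by an induction that uses total reality. We use piecewise polynomial maps, which allow the pieces to overlap and cover everything.

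An *annihilating measure* on a compact subset of $\mathbb C^N$ is a complex Borel measure on that set which is orthogonal to all holomorphic polynomials.

## 2. An algebraic criterion for approximation

Algebraic sets may be reducible. A polynomial map $f$ is *finite* on an algebraic set $X$ if the coordinate ring $\mathbb C[X]$ is a finitely generated module over the unital subalgebra generated by the components of $f$. Such a map is finite on every algebraic subset of $X$. It has finite fibres, and it maps algebraic subsets of $X$ onto algebraic sets of the same dimension.

Write $f^*(y)=\overline{f(\bar y)}$ for the map obtained by conjugating the coefficients of $f$.

**Definition.** Let $f,g$ be maps defined on $X$. An *$(f,g)$-chain* in $X$ is an infinite sequence $y_0,y_1,\dots$ of points of $X$ such that $y_j\ne y_{j+1}$ for all $j$ and
$$f(y_j)=f(y_{j+1})\quad(j\text{ even}),\qquad g(y_j)=g(y_{j+1})\quad(j\text{ odd}).$$
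Nonconsecutive points may coincide.

**Proposition 2.1.** *Suppose that $f:\mathbb C^N\to\mathbb C^n$ is a polynomial map which is finite on $X$, and that $X$ contains no $(f,f^*)$-chain. Then the polynomials in $f_1,\dots,f_n$ are dense in $C(K)$ for every compact $K\subset X\cap\mathbb R^N$.*

*Proof.* Suppose not. By the Hahn–Banach theorem, there is a nonzero measure $\mu$ on $K$ orthogonal to all polynomials in $f$. Let $Y\subset X$ be the complex Zariski closure of $\operatorname{supp}\mu$, and put $e=\dim Y\ge0$. Since $\operatorname{supp}\mu\subset\mathbb R^N$, the set $Y$ is invariant under conjugation. Hence both $f$ and $f^*$ are finite on $Y$.

Let $R=\mathbb C[Y]$, and let $R_0\subset R$ be the unital subalgebra generated by $f_1,\dots,f_n$.

*Step 1. If $s\in R$ and $sR\subset R_0$, then $s=0$.*

The measure $s\mu$ is orthogonal to every polynomial on $\mathbb R^N$. By the Weierstrass theorem, $s\mu=0$. So $s$ vanishes on $\operatorname{supp}\mu$, and therefore on $Y$.

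*Step 2. Most points of $Y$ are not alone in their $f$-fibre.*

Since $f|_Y$ has finite fibres, the rank theorem shows that its generic rank on each $e$-dimensional component is $e$. So there is an algebraic set $Y'\subset Y$ of dimension less than $e$ (empty if $e=0$) with the following property: at each $y\in Y\setminus Y'$, the set $Y$ is smooth and $df_y$ is injective on $T_yY$.

We claim that for each such $y$ there is $y'\in Y\setminus\{y\}$ with $f(y')=f(y)$. Suppose there is none. Let $\mathfrak m$ be the ideal of $R_0$ generated by the functions $f_i-f_i(y)$. The ideal $\mathfrak mR$ has $y$ as its only zero on $Y$. Its generators span the cotangent space at $y$, so they generate the maximal ideal of the local ring of $Y$ at $y$. It follows that $R/\mathfrak mR=\mathbb C$. In particular $R=R_0+\mathfrak mR$, that is,
$$\mathfrak m\,(R/R_0)=R/R_0 .$$
The $R_0$-module $R/R_0$ is finitely generated. By Nakayama's lemma, it is annihilated by some $s\in1+\mathfrak m$. Then $sR\subset R_0$ and $s(y)=1$, contrary to Step 1. This proves the claim.

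By conjugation, the same claim holds for $f^*$ at every point of $Y$ outside the conjugate of $Y'$.

*Step 3. Construction of a chain.*

Let $Y_0$ be the union of $Y'$ and its conjugate, and put
$$Y_{j+1}=Y\cap\Big(f^{-1}\big(f(Y_j)\big)\cup (f^*)^{-1}\big(f^*(Y_j)\big)\Big).$$
By finiteness, each $Y_j$ is algebraic of dimension less than $e$. Hence $Y^\circ=Y\setminus\bigcup_jY_j$ is nonempty. It is a union of fibres of $f|_Y$, and also a union of fibres of $f^*|_Y$. By Step 2, each of these fibres has at least two points.

Start at any point of $Y^\circ$, and move alternately to another point of the same $f$-fibre and to another point of the same $f^*$-fibre. This gives an $(f,f^*)$-chain, a contradiction. ∎

## 3. Proofs of Theorems B and A

In the next two lemmas, $X,m,n,d$ are as in Theorem B.

**Lemma 3.1.** *The pairs $(f,g)\in\mathcal P_d^2$ for which $X$ contains an $(f,g)$-chain lie in a proper complex algebraic subset of $\mathcal P_d^2$.*

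*Proof.* Given a chain, consider $y_0,\dots,y_{m+1}$. Join consecutive points by an edge, labelled $f$ or $g$ according to the equation imposed on them. There are two cases.

1. The points are distinct. We get a path with $r=m+2$ vertices and $\ell=m+1$ edges.
2. There is a first repetition $y_j=y_i$ with $i<j$. We get a cycle with $r=j-i\ge2$ distinct vertices and $\ell=r$ edges. For $r=2$ this is a double edge. Both labels occur on the cycle.

In both cases $r\le m+2$, and the edges carrying a given label form a forest. Also
$$rm<\ell n. \tag{1}$$
For the path this follows from $(m+2)m<(m+1)^2$, and for the cycle from $m<n$.

Only finitely many labelled graphs arise in this way. Fix one. Let $I$ be the constructible set of all $(v_1,\dots,v_r,f,g)\in X^r\times\mathcal P_d^2$ such that the $v_i$ are distinct and satisfy the edge equations.

Polynomials of degree at most $d$ take arbitrary values at any $d+1$ distinct points, and $r\le d+1$. The differences of a function along the edges of a forest can be prescribed arbitrarily. So for fixed distinct $v_1,\dots,v_r$, the edge equations are $\ell n$ independent linear conditions on $(f,g)$. By (1),
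$$\dim I\le rm+\dim\mathcal P_d^2-\ell n<\dim\mathcal P_d^2.$$
Hence the projection of $I$ to $\mathcal P_d^2$ is not Zariski dense. ∎

**Lemma 3.2.** *Every $f\in\mathcal P_d$ outside a proper complex algebraic subset is finite on $X$.*

*Proof.* Let $\widetilde X\subset\mathbb P^N$ be the projective closure of $X$. The set $X_\infty=\widetilde X\setminus X$ has dimension at most $m-1$. Vanishing of the degree $d$ part of $f$ at a given point of $X_\infty$ imposes $n>m-1$ independent linear conditions on $f$. Thus, for $f$ outside a proper algebraic subset, the degree $d$ part has no zero on $X_\infty$.

For such $f$, homogenization in degree $d$ gives a morphism
$$[x_0^d:f_1^{\rm hom}:\dots:f_n^{\rm hom}]:\widetilde X\to\mathbb P^n$$
under which the preimage of $\mathbb C^n$ is $X$. So $f|_X$ is a proper morphism between affine algebraic sets, and is therefore finite. ∎

**Proof of Theorem B.** By Lemma 3.1, there is a nonzero polynomial $\Phi$ on $\mathcal P_d^2$ that vanishes at every pair admitting a chain. Then $\Phi(f,f^*)$ is a nonzero polynomial in the coefficients of $f$ and their conjugates. Its zero set is a proper real algebraic subset of $\mathcal P_d$. Outside this set and the set of Lemma 3.2, Proposition 2.1 applies. ∎

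**Proof of Theorem A.** Let $\mathcal G$ be the set of $f\in C^\infty(M,\mathbb C^n)$ whose components generate $C(M)$. If $(u_i)$ is a dense sequence in $C(M)$, then
$$\mathcal G=\bigcap_{i,j}\ \bigcup_{Q\in\mathbb C[z]}\big\{f:\ \|u_i-Q\circ f\|_M<1/j\big\}. \tag{2}$$
So $\mathcal G$ is a $G_\delta$.

By the Nash–Tognoli theorem [BCR, Chapter 14], every closed smooth manifold is diffeomorphic to a nonsingular real algebraic set. Apply this to $M$, or to its double if $M$ has boundary. We may then assume that $M$ is a smooth submanifold of $\mathbb R^N$ contained in a complex algebraic set $X$ of dimension $m$.

Restrictions of polynomial maps are dense in $C^\infty(M,\mathbb C^n)$. By Theorem B, each polynomial map is a limit of polynomial maps in $\mathcal G$, within a fixed space $\mathcal P_d$. Hence the polynomial maps in $\mathcal G$ are dense in $C^\infty(M,\mathbb C^n)$.

Since $2n>2m$, embeddings form a dense open subset of $C^\infty(M,\mathbb C^n)$. An embedding in $\mathcal G$ satisfies $P(f(M))=C(f(M))$, so its image is polynomially convex. This proves the generic statement.

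If $M$ is closed and real-analytic, its diffeomorphism with the algebraic model can be chosen real-analytic, by the Grauert–Morrey approximation theorem. The polynomial embeddings in $\mathcal G$ are then real-analytic on $M$.

Finally, $m$ generators of $C(M)$ would embed $M$ topologically in $\mathbb C^m$ as a polynomially convex set. For closed $M$ this is impossible by [St, Corollary 2.3.5]. ∎

## 4. Convexity in families

We now turn to Theorem C and use its notation. The argument does not use Theorem B.

Embed $Z$ as a closed complex submanifold of some $\mathbb C^N$. By Cartan's extension theorem, polynomials are dense in $\mathcal O(Z)$, and the $\mathcal O(Z)$-hull of a compact subset of $Z$ is its polynomial hull in $\mathbb C^N$. The space $\mathcal F$ is closed in the Fréchet space $C^\infty(T\times M,\mathbb C^N)$, so it is a Baire space.

We need three elementary facts about hulls.

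- **(H1)** If $K_j\to K$ in the Hausdorff metric and $p_j\in\widehat{K_j}$, then $(p_j)$ is bounded and its limit points lie in $\widehat K$.
- **(H2)** Let $K'\subset K$ be compact, and let $Q$ be a polynomial vanishing on $K\setminus K'$. If $p\in\widehat K$ and $Q(p)\ne0$, then $p\in\widehat{K'}$.
- **(H3)** The union of a polynomially convex compact set and a finite set is polynomially convex.

Fact (H1) is immediate from the definition. For (H2), let $P$ be any polynomial, take $j$-th roots in $|Q(p)||P(p)|^j\le\|Q\|_K\|P\|_{K'}^j$, and let $j\to\infty$. Fact (H3) follows from (H2) by choosing $Q$ to vanish on the finite set.

The main step is the following general position lemma.

**Lemma 4.1.** *Let $m<n$ and $s=n+q$. Let $C\subset\mathbb R^m$ be compact and nonempty, let $r>0$, and let $k\in\mathbb N$. Every smooth $\varphi:\mathbb R^q\times\mathbb R^m\to\mathbb C^n$ can be approximated in $C^k$ on compact sets by $C^k$ maps $\psi$ with the following property.*

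*For all $t\in\mathbb R^q$ and $w\in\mathbb C^n$, there are points $x_1,\dots,x_s\in C$ and a polynomial $Q$ on $\mathbb C^n$ such that $Q(w)\ne0$ and*
$$Q(\psi_t(x))=0\quad\text{for all }x\in C\text{ with }\min_j|x-x_j|>r.$$

*Proof.* We may assume that $\varphi$ is polynomial. Put $\rho=r/4$. Cover $C$ by finitely many closed balls $E_\alpha$ of radius $\rho$, with centres $a_\alpha\in C$.

Choose a $C^k$ function $\chi$ on $\mathbb R$ that equals $1$ on $(-\infty,\rho^2]$, equals $0$ on $[4\rho^2,\infty)$, and is a polynomial in between. Put $\chi_\alpha(x)=\chi(|x-a_\alpha|^2)$. At each point, $\chi_\alpha$ agrees with one of three polynomials. Let $\mathbb K_0\subset\mathbb C$ be a countable field containing the coefficients of all these polynomials and of $\varphi$.

Choose arbitrarily small vectors $c_\alpha\in\mathbb C^n$ whose coordinates, taken all together, are algebraically independent over $\mathbb K_0$. Set
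$$\psi(t,x)=\varphi(t,x)+\sum_\alpha\chi_\alpha(x)\,c_\alpha .$$

Fix $t$ and $w$. Call an index $\alpha$ *bad* if every polynomial vanishing on $\psi_t(E_\alpha)$ also vanishes at $w$. Let $J$ be a maximal set of bad indices whose centres have pairwise distances greater than $3\rho$. We claim that $|J|\le s$.

Define the fields
$$\mathbb K_1=\mathbb K_0(c_\beta:\beta\notin J),\qquad \mathbb K_2=\mathbb K_1(t,w),$$
where adjoining a vector means adjoining its coordinates.

Let $\alpha\in J$. On $E_\alpha$ we have $\chi_\alpha=1$, and $\chi_\beta=0$ for all other $\beta\in J$. So at each point of $E_\alpha$, the map $\psi_t-c_\alpha$ agrees with one of finitely many polynomial maps $\mathbb R^m\to\mathbb C^n$ with coefficients in $\mathbb K_2$. Since $n>m$, the components of each such map are algebraically dependent over $\mathbb K_2$. Multiplying the resulting relations gives a nonzero $P_\alpha\in\mathbb K_2[z_1,\dots,z_n]$ with
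$$P_\alpha(\psi_t(x)-c_\alpha)=0\qquad(x\in E_\alpha).$$
Since $\alpha$ is bad, $P_\alpha(w-c_\alpha)=0$. This is a nontrivial algebraic relation over $\mathbb K_2$ among the coordinates of $c_\alpha$. Counting transcendence degrees over $\mathbb K_1$, we obtain
$$n|J|\ \le\ \operatorname{trdeg}_{\mathbb K_1}\mathbb K_2(c_\alpha:\alpha\in J)\ \le\ (q+n)+(n-1)|J|.$$
This proves the claim.

Choose $x_1,\dots,x_s\in C$ so that they include the centres $a_\beta$, $\beta\in J$. By maximality of $J$, each ball $E_\alpha$ with $\alpha$ bad lies within distance $4\rho=r$ of one of these centres. For each $\alpha$ that is not bad, choose a polynomial that vanishes on $\psi_t(E_\alpha)$ but not at $w$. Their product is the required $Q$. ∎

**Proposition 4.2.** *Let $L'\subset Z$ be compact and polynomially convex. Let $S\subset T$ and $B\subset M\setminus A$ be compact. For a generic $F\in\mathcal F$, the set $L'\cup F_t(B)$ is polynomially convex for all $t\in S$.*

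*Proof.* Let $\mathcal U(S,B,\varepsilon)$ be the set of $F\in\mathcal F$ such that, for all $t\in S$, every point of the hull of $L'\cup F_t(B)$ is at distance less than $\varepsilon$ from $L'\cup F_t(B)$. By (H1) and compactness of $S$, this condition is open under uniform convergence on $S\times B$, even among continuous maps. Thus
$$\mathcal G(S,B)=\bigcap_j\mathcal U(S,B,1/j)$$
is a $G_\delta$. We must show that it is dense.

*Localization.* Call an open set $U\subset Z$ a *chart* if some linear map $\pi:\mathbb C^N\to\mathbb C^n$ maps it biholomorphically onto an open subset of $\mathbb C^n$. Charts cover $Z$.

Fix any element of $\mathcal F$. Write $S=\bigcup_aS_a$ and $B=\bigcup_iC_i$ as finite unions of nonempty compact sets, each contained in a coordinate neighbourhood. Take these sets so small that the given map sends each $S_a\times C_i$ into a chart $U_{a,i}$. Let $\mathcal V\subset\mathcal F$ be the open set of all maps that send each $S_a\times C_i$ into $U_{a,i}$. It suffices to prove density in $\mathcal V$.

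By Baire's theorem we may treat each $S_a$ separately, so assume that $S=S_a$. We add the sets $C_i$ one at a time, starting from $\mathcal G(S,\varnothing)=\mathcal F$. Write $B'=C_1\cup\dots\cup C_{i-1}$ and $C=C_i$. By induction and Baire's theorem, it is enough to prove:

$(*)$ Every $F\in\mathcal V\cap\mathcal G(S,B')$ lies in the closure of $\mathcal U(S,B'\cup C,\varepsilon)$, for each $\varepsilon>0$.

*Choice of constants.* Let $s=n+q$. For $t\in S$ and $\mathbf x=(x_1,\dots,x_s)\in C^s$, the set
$$K_{t,\mathbf x}=L'\cup F_t(B')\cup\{F_t(x_1),\dots,F_t(x_s)\}$$
is polynomially convex by (H3). By (H1) and compactness of $S\times C^s$, there is $\delta\in(0,\varepsilon/2)$ such that, for all $(t,\mathbf x)$, the hull of the closed $\delta$-neighbourhood of $K_{t,\mathbf x}$ lies within $\varepsilon/2$ of $K_{t,\mathbf x}$.

Working in coordinates, choose $r>0$ so that $|F_t(x)-F_t(x')|<\delta/2$ whenever $t\in S$, $x,x'\in C$ and $|x-x'|\le r$.

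*The perturbation.* Let $(U,\pi)$ be the chart containing $F(S\times C)$. Choose a smooth cutoff function $\eta$ equal to $1$ on $S\times C$. Take its support compact, contained in $F^{-1}(U)$ and in the product coordinate neighbourhood, and disjoint from $T\times A$.

Fix any $k$. Apply Lemma 4.1 to a smooth $\varphi$ that equals $\pi\circ F$ near $\operatorname{supp}\eta$. Define
$$G=(\pi|_U)^{-1}\big(\varphi+\eta\,(\psi-\varphi)\big)$$
near $\operatorname{supp}\eta$, and $G=F$ elsewhere. The map $G$ can be made arbitrarily $C^k$-close to $F$. In particular, we may assume $|G-F|<\delta/2$. On $S\times C$ we have $\pi\circ G=\psi$.

*The hull of the perturbed set.* Let $t\in S$, $K=L'\cup G_t(B'\cup C)$ and $p\in\widehat K$. Lemma 4.1, with $w=\pi(p)$, gives $\mathbf x$ and $Q$. The polynomial $Q\circ\pi$ is nonzero at $p$ and vanishes on $K\setminus K'$, where
$$K'=L'\cup G_t(B')\cup G_t\big(\{x\in C:\min_j|x-x_j|\le r\}\big).$$
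By (H2), $p\in\widehat{K'}$. The set $K'$ lies within $\delta$ of $K_{t,\mathbf x}$, so $p$ lies within $\varepsilon/2$ of $K_{t,\mathbf x}$. In turn, $K_{t,\mathbf x}$ lies within $\delta/2$ of $K$. Hence $\operatorname{dist}(p,K)<\varepsilon$.

Thus $G$ satisfies the condition defining $\mathcal U(S,B'\cup C,\varepsilon)$. This condition is open under uniform convergence, so it persists when $\psi$ is replaced by a sufficiently $C^k$-close smooth map. Since $k$ was arbitrary, $(*)$ follows. ∎

## 5. Generic maps decompose into totally real pieces

To pass from convexity to approximation, we need only a weak structural property of the CR singular set.

**Proposition 5.1.** *For a generic $F\in\mathcal F$ and every $t\in T$, the set $M\setminus A$ is a countable union of compact sets, each of which is mapped by $F_t$ into a totally real submanifold of $Z$.*

*Proof. Step 1. A set of jets of large codimension.*

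Let $\mathcal J$ be the space of polynomial maps $\mathbb R^m\to\mathbb C^n$ of degree at most $k$, and put $D_d=\binom{k+d}{d}$. For $1\le d\le m$, let $\Sigma_d$ be the set of $\sigma\in\mathcal J$ that satisfy
$$\sigma\circ\iota\equiv H\circ g\quad\text{modulo terms of degree}>k \tag{3}$$
for some polynomial maps $\iota,g,H$ of degree at most $k$ of the following kinds:

- $\iota:(\mathbb R^d,0)\to(\mathbb R^m,0)$ is the standard parametrization of a graph over a coordinate $d$-plane;
- $g:(\mathbb R^d,0)\to(\mathbb C^{d-1},0)$ is arbitrary;
- $H:\mathbb C^{d-1}\to\mathbb C^n$ is holomorphic.

The set $\Sigma_d$ is semialgebraic. The triple $(\iota,g,H)$ depends on at most
$$(m-d)D_d+2(d-1)D_d+2nD_{d-1}$$
real parameters. For a fixed triple, (3) imposes $2nD_d$ independent real affine conditions on $\sigma$, because $\iota$ is a graph. Since $d\le m<n$ and $D_d/D_{d-1}=(k+d)/d$, we get
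$$\operatorname{codim}\Sigma_d\ \ge\ (2n-m-d+2)D_d-2nD_{d-1}\ \ge\ \Big(\frac{4k}{m}-2n\Big)D_{d-1}.$$
Fix $k$ so large that $4k/m-2n>m+q$. Let $\Sigma$ be the closure of $\bigcup_d\Sigma_d$. It is semialgebraic of codimension greater than $m+q$.

Fix countable atlases on $T$, $M\setminus A$ and $Z$, the last one holomorphic. For a generic $F\in\mathcal F$, the $k$-th Taylor polynomial of $F_t$ at $x$, computed in these charts, lies outside $\Sigma$ for all $t\in T$ and $x\in M\setminus A$. Indeed, if $(t,x)$ and $F(t,x)$ are restricted to compact subsets of the charts, the condition is open. It is dense by Thom's jet transversality theorem, applied to the finitely many strata of $\Sigma$. The perturbation is needed only near a compact set disjoint from $T\times A$, so it can be made within $\mathcal F$. Countably many such conditions suffice.

Fix such an $F$, and fix $t$.

*Step 2. Every nonempty relatively closed $E\subset M\setminus A$ has a nonempty relatively open subset that $F_t$ maps into a totally real submanifold.*

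Among all smooth locally closed submanifolds of $M\setminus A$ that contain a nonempty relatively open subset of $E$, choose one, $W$, of least dimension $d$. Let $E'\subset W$ be such a relatively open subset. If $d=0$, the assertion is clear. Otherwise, shrink $W$ and $E'$ so that $W$ is a graph over an open subset of a coordinate $d$-plane in one chart, and $F_t(W)$ lies in one chart of $Z$.

If a smooth real function $h$ on $W$ vanishes on $E'$, then so does $dh$. Otherwise, near some point of $E'$, the set $\{h=0\}$ would be a submanifold of smaller dimension containing a nonempty open part of $E'$. By induction, every smooth function on $W$ that vanishes on $E'$ vanishes there to infinite order.

Write $\varphi=F_t|_W$ in coordinates. Its Jacobian is a complex $n\times d$ matrix. Let $\nu$ be the largest complex rank of this matrix on $E'$, attained at a point $x$. If $\nu=d$, then $\varphi$ is a totally real embedding near $x$, and we are done.

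Suppose that $\nu<d$. All minors of size $\nu+1$ vanish on $E'$, so they vanish to infinite order at $x$. Pass to formal Taylor series at $x$, with complex coefficients. After reordering the components, the series
$$g_i=\varphi_i-\varphi_i(x),\qquad 1\le i\le\nu,$$
have linearly independent linear parts. Complete them by linear forms to a formal coordinate system $g_1,\dots,g_d$.

The vanishing of the minors gives $dg_1\wedge\dots\wedge dg_\nu\wedge d\varphi_j=0$ for every $j$. Hence $\partial\varphi_j/\partial g_i=0$ for $i>\nu$. Each $\varphi_j$ is therefore a formal power series in $g_1,\dots,g_{d-1}$. Truncating at order $k$ gives (3) for the Taylor polynomial of $F_t$ at $x$. This contradicts Step 1.

*Step 3. Exhaustion.*

Call a subset of $M\setminus A$ *admissible* if it is a countable union of compact sets, each mapped by $F_t$ into a totally real submanifold. The union $\Omega$ of all admissible open sets is admissible, by the Lindelöf property.

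Suppose that $E=(M\setminus A)\setminus\Omega$ is nonempty. Step 2 gives an open set $V\subset M\setminus A$ such that $V\cap E$ is nonempty and is mapped into a totally real submanifold. Since $V\cap E$ is $\sigma$-compact, the open set $\Omega\cup V=\Omega\cup(V\cap E)$ is admissible. This contradicts the definition of $\Omega$. ∎

## 6. Proofs of Theorem C and the corollaries

We use the theorem of O'Farrell, Preskenis and Walsh [OPW], [St, Theorem 6.3.2]. Combined with the Oka–Weil theorem, it gives the following statement.

**(OPW)** *Let $E\subset\mathbb C^N$ be compact and polynomially convex, and let $E_0\subset E$ be closed. Suppose that $E\setminus E_0$ is locally contained in smooth totally real submanifolds. Then every continuous function on $E$ that vanishes on $E_0$ belongs to $P(E)$.*

**Proof of Theorem C.** Choose polynomially convex compact neighbourhoods $L_j$ of $L$ in $Z$ with $\bigcap_jL_j=L$. If $L$ is empty, take them empty. Choose exhaustions of $T$ and $M\setminus A$ by compact sets $S_i$ and $B_i$. A generic $F$ satisfies the conclusion of Proposition 5.1, and that of Proposition 4.2 for all the triples $(L_j,S_i,B_i)$.

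Fix such an $F$, a parameter $t$, and a compact $B\subset M$. Put $K=L\cup F_t(B)$. We claim that *every annihilating measure on $K$ is supported in $L$.*

Fix $j$. The set $B\setminus F_t^{-1}(\operatorname{int}_ZL_j)$ is compact and disjoint from $A$. So for large $i$, the set $K'=L_j\cup F_t(B_i)$ contains $K$ and is polynomially convex. Let $E$ be the smallest closed set that contains $L_j$ and the supports of all annihilating measures on $K'$.

The set $E$ is polynomially convex. Indeed, a point $p\in\widehat E\setminus E$ would lie in $K'$ and would have a representing measure $\lambda$ on $E$. Then $\lambda-\delta_p$ would be an annihilating measure on $K'$ that is not supported in $E$.

Suppose that $E\ne L_j$. By Proposition 5.1, the locally compact space $E\setminus L_j$ is covered by countably many compact subsets of totally real submanifolds. By Baire's theorem, some nonempty relatively open $U\subset E\setminus L_j$ lies in one totally real submanifold. Apply (OPW) with $E_0=E\setminus U$. It shows that every annihilating measure on $E$, and hence every annihilating measure on $K'$, is supported in $E\setminus U$. This contradicts the minimality of $E$.

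So $E=L_j$. Since $j$ was arbitrary, the claim follows.

If $u\in C(K)$ and $u|_L\in P(L)$, the claim shows that $u$ is orthogonal to every annihilating measure on $K$. By the Hahn–Banach theorem, $u\in P(K)$.

Finally, suppose that $p\in\widehat K\setminus K$, and let $\lambda$ be a representing probability measure for $p$ on $K$. The measures $(z_i-p_i)\lambda$ are annihilating, and the functions $z_i-p_i$ have no common zero on $K$. By the claim, $\lambda$ is supported in $L$. Then $p\in\widehat L=L$, a contradiction. So $K$ is polynomially convex. ∎

Taking $Z=\mathbb C^n$, $T$ a point and $L=A=\varnothing$ gives a second proof of the smooth part of Theorem A. A manifold with boundary is treated as a compact subset of its double.

**Proof of Corollary D.** Let $\mathcal E$ be the space of smooth embeddings $M\to Z$. Let $\mathcal G\subset\mathcal E$ consist of those $f$ with $P(f(M))=C(f(M))$. As in (2), $\mathcal G$ is a $G_\delta$. Its members have $\mathcal O(Z)$-convex image. It therefore suffices to show that every continuous map $\gamma$ from a closed $q$-ball $D$ to $\mathcal E$ is homotopic, relative to $\partial D$, to one that sends $T=D\setminus\partial D$ into $\mathcal G$.

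Consider the completely metrizable space of continuous maps $D\to C^\infty(M,Z)$ that equal $\gamma$ on $\partial D$. Let $\Gamma$ be the subset of maps into $\mathcal E$ that are homotopic to $\gamma$ in $\mathcal E$ relative to $\partial D$. This subset is open: nearby maps are joined by a linear homotopy in $\mathbb C^N$, followed by a smooth neighbourhood retraction onto $Z$. So $\Gamma$ is a Baire space.

For compact $S\subset T$, the set $\{\gamma'\in\Gamma:\gamma'(S)\subset\mathcal G\}$ is a $G_\delta$. It is also dense. To see this, approximate a given $\gamma'$ near $S$ by a smooth map $F:T\times M\to Z$. Perturb $F$ using Theorem C with $L=A=\varnothing$. Then patch it with $\gamma'$, using a cutoff function in $t$ and the retraction.

Intersecting these sets over an exhaustion of $T$ gives the required map. ∎

**Proof of Corollary E.** We follow the scheme of [AW]. Izzo and Stout [IS] proved that every compact surface, with or without boundary, embeds smoothly in $\mathbb C^3$ as a set $\Delta$ such that $\widehat\Delta\setminus\Delta$ is nonempty and contains no analytic disc. Take $\Delta$ to be such a disc, regard it as a subset of $\mathbb C^{m+1}$, and fix $p\in\widehat\Delta\setminus\Delta$.

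Let $B$ be the given manifold. Let $M=B$ if $B$ is closed, and let $M$ be the double of $B$ otherwise. Choose a smooth closed $2$-disc $A$ in the interior of $B$. Any two smoothly embedded closed $2$-discs in $\mathbb R^{2m+2}$ are ambient isotopic. So there is an embedding $F^0:M\to\mathbb C^{m+1}$ with $F^0(A)=\Delta$.

Apply Theorem C with $T$ a point and $L=\widehat\Delta$. Omitting the point $p$ is an open dense condition in $\mathcal F$, because $p\notin\Delta$ and $m<2m+2$. We obtain an embedding $F$ near $F^0$ such that $K=F(B)$ contains $\Delta$, does not contain $p$, and has polynomially convex union with $\widehat\Delta$. Hence $\widehat K=K\cup\widehat\Delta$, and
$$p\in\widehat K\setminus K\subset\widehat\Delta\setminus\Delta .$$
This proves the corollary. ∎
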